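\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Gc}{G_{\rm con}}
\newcommand{\Gd}{G_{\rm dis}}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title[The squared Lorentzian law]{Mass gap and the squared Lorentzian law\\
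for the ground state of the random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state of the nearest-neighbour Ising ferromagnet in an
independent Gaussian random field.  On $\Z^2$ at every strength of disorder,
and on $\Z^d$ whenever the influence of boundary conditions decays
exponentially, we determine the asymptotics of its two averaged correlation
functions.  The connected function has the Ornstein--Zernike form
$|x|^{-(d-1)/2}e^{-\xi(x)}$.  The disconnected function has the form
$|x|^{-(d-3)/2}e^{-\xi(x)}$, which is the squared Lorentzian law predicted in
the physics literature.  The amplitudes are positive and real-analytic.  The
common rate $\xi$ is an analytic, strictly convex norm, and it also gives the
exact exponential rate of the boundary influence.

Both laws come from an exact renewal representation with a mass gap.  To
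obtain it, we resample the field where a long avalanche is narrow, and route
the avalanche through a single site whose field is uniformly distributed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theory of Ornstein and Zernike~\cite{OZ} predicts that, away from
criticality, the Fourier transform of a pair correlation function has a simple
pole.  The scattering line is then a Lorentzian, and in real space the
correlation is an exponential multiplied by $|x|^{-(d-1)/2}$.  Non-perturbative
proofs of this prediction, such as \cite{CI,CIV}, treat the object that carries
the correlation as a random walk whose steps are irreducible pieces.  They rest
on a \emph{mass gap}: these pieces must decay at a strictly faster exponential
rate than the correlation does.

A quenched random field is expected to change the answer.  There are now two
correlation functions.  The \emph{connected} one is the mean response of a spin
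to the field at a distant site.  The \emph{disconnected} one is the covariance,
over the disorder, of two local magnetisations.  If spins responded linearly to
the field, the second would be a multiple of the convolution square of the
first, and so would have a double pole.  This squared Lorentzian is a basic
feature of the physical theory of the random field Ising model \cite{IM,PS},
and it has been observed in two- and three-dimensional diluted
antiferromagnets \cite{Y}.  At zero temperature, however, the response is far
from linear.  A distant spin reacts only when a rare avalanche flips a whole
connected set of spins at once.

In dimensions $d\ge2$, rigorous work on the decay of these correlations has
produced bounds rather than asymptotics.  For $d=2$ it led to the theorem of
Ding and Xia \cite{DX} and of Aizenman, Harel and Peled \cite{AHP} that the
decay is exponential at every strength of disorder.  The usual route to sharp
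asymptotics is not available here.  A long avalanche is not a monotone event,
because a large field of either sign stops it.  Nor is it a chain of local
events, because it requires a balance of energy along its whole length.

In this article we prove both the Ornstein--Zernike law and the squared
Lorentzian law for the ground state.  The results are unconditional in the
plane.  In higher dimensions they hold throughout the regime of exponential
decay.

\subsection{Setting, renewal structure and the mass gap}

Let $d\ge2$.  Let $h=(h_v:v\in\Z^d)$ be independent Gaussian variables with a
common, arbitrary mean and with variance $\varepsilon^2>0$.  Denote their
density by $\rho$.  For a finite $V\subset\Z^d$ with outer vertex boundary
$\partial V$, and given spins on $\partial V$, the energy of
$\sigma\in\{-1,1\}^V$ is
\[
 \mathcal H(\sigma)\,=\,-\sum_{\{u,v\}:\,u\sim v,\ \{u,v\}\cap V\ne\emptyset}
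 \sigma_u\sigma_v\,-\,\sum_{v\in V}h_v\sigma_v\,.
\]
Write $\sigma^{V,\pm}$ for the almost surely unique minimisers under the two
constant boundary conditions.  With $\Lambda_L=[-L,L]^d\cap\Z^d$, the
\emph{boundary influence} is
$m(L)=\PP(\sigma_0^{\Lambda_L,+}\ne\sigma_0^{\Lambda_L,-})$.  Our one
hypothesis is that, for some $C,c>0$,
\begin{equation}\label{e.decay}
 m(L)\,\le\,Ce^{-cL}\qquad\text{for all }L\,.
\end{equation}
When $d=2$, this holds for every $\varepsilon>0$ and every mean
\cite[Theorem~1.1]{AHP}; see also \cite{DX}.  When $d\ge3$, it holds for all
large $\varepsilon$ \cite[Appendix~A]{AP}.

Under \eqref{e.decay}, $\sigma^{\Lambda_L,+}$ and $\sigma^{\Lambda_L,-}$ have a
common limit $\sigma=\sigma(h)$, the \emph{ground state}.  The connected and
disconnected correlation functions are
\[
 \Gc(x)\,=\,\varepsilon^{-2}\Cov(h_0,\sigma_x)\,,\qquad
 \Gd(x)\,=\,\Cov(\sigma_0,\sigma_x)\,.
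\]
The first is also the derivative of $\E\sigma_x$ with respect to the mean of
$h_0$.  Our main structural result expresses both in terms of one random walk.

\begin{theorem}[Renewal representation and mass gap]\label{t.renewal}
Assume \eqref{e.decay}, and let $\ell\in\R^d$ satisfy $|\ell|_1=1$.  There are
$\zeta=\zeta(\ell)\in(0,\infty)$ and functions
$f,a_0,a_1,b_0,b_1,b_2:\Z^d\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item For some $C,c>0$, each function is at most
$Ce^{-\zeta\ell\cdot x-c|x|}$.
\item The weights $e^{\zeta\ell\cdot x}f(x)$ form a probability measure on
$\{\ell\cdot x>1\}$ that charges every $x$ for which $\ell\cdot x$ is large.
Neither $a_1$ nor $b_2$ vanishes identically.
\item With $U=\sum_{j\ge0}f^{*j}$,
\[
 \Gc\,=\,a_0+a_1*U\,,\qquad \Gd\,=\,b_0+b_1*U+b_2*U*U\,.
\]
\end{enumerate}
\end{theorem}

Write $\widehat k(t)=\sum_xe^{t\cdot x}k(x)$.  Then
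$\widehat U=(1-\widehat f\,)^{-1}$, and by~(1) the transforms of the six
functions are analytic near $\zeta\ell$.  So $\widehat G_{\rm con}$ has a simple pole, and
$\widehat G_{\rm dis}$ a double pole, on the same surface $\{\widehat f=1\}$.

\subsection{Point-to-plane asymptotics}

The rate in the axial direction is the exact rate in \eqref{e.decay}.

\begin{theorem}[Rate of the boundary influence]\label{t.boundary}
Under \eqref{e.decay}, as $L\to\infty$,
\[
 m(L)\,=\,\exp\bigl\{-\zeta(e_1)L+O(L^{1/2}\log L)\bigr\}\,.
\]
\end{theorem}

\subsection{Ornstein--Zernike consequences}

Let $\cW$ be the closure of $\{t\in\R^d:\widehat G_{\rm con}(t)<\infty\}$, and set
$\xi(x)=\sup_{t\in\cW}t\cdot x$.

\begin{theorem}[Lorentzian and squared Lorentzian laws]\label{t.oz}
Let $d=2$ and $\varepsilon>0$; or let $d\ge3$ and assume \eqref{e.decay}.  Then
$\xi$ is a norm, real-analytic away from the origin, with a strictly convex
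unit ball.  There are positive real-analytic functions $A_{\rm con}$ and
$A_{\rm dis}$ on $S^{d-1}$ such that, as $|x|\to\infty$, uniformly in
$\hat x=x/|x|$,
\begin{align*}
 \Gc(x)&\,=\,A_{\rm con}(\hat x)\,|x|^{-(d-1)/2}\,e^{-\xi(x)}\,(1+o(1))\,,\\
 \Gd(x)&\,=\,A_{\rm dis}(\hat x)\,|x|^{-(d-3)/2}\,e^{-\xi(x)}\,(1+o(1))\,.
\end{align*}
\end{theorem}

In the plane, the power in front of the disconnected correlation thus grows,
as $|x|^{1/2}$.

\subsection{Related work and further directions}

Aizenman and Wehr \cite{AW} proved that $m(L)\to0$ when $d=2$.  Quantitative
bounds by Chatterjee \cite{Ch18} and by Aizenman and Peled \cite{AP} preceded
the exponential bounds of \cite{DX,AHP}.  The dependence of the correlation
length on a small $\varepsilon$ is studied in \cite{DW,BN}.  Our results are
complementary: $\varepsilon$ is fixed and the distance grows.

The closest predecessors of Theorem~\ref{t.oz} concern graphs without loops.
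Lucibello, Morone and Rizzo \cite{LMR} derived the double pole for chains and
locally tree-like graphs; see also \cite{MPR}.  Angelini, Lucibello, Parisi,
Ricci-Tersenghi and Rizzo \cite{ALPRR} analysed the zero-temperature effective
coupling between distant spins on the Bethe lattice.  They obtained both laws
on $\Z^d$ at the leading order of a loop expansion.  We know of no earlier
proof of either law for $d\ge2$, even at strong disorder.

Renewal theory for another non-monotone event, a long finite connection in
supercritical percolation, has been developed by Fribergh and Hammond \cite{FH}
and by Aoun and Khettabi \cite{AK}.  From \cite{FH} we use the technique of
locating narrow places by a linear bound on size and resampling there to create
renewal.  We also use the local renewal theorem proved there, and the argument
that assembles the analyses for different $\ell$ into one convex body.

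Several other tools are borrowed.  The exclusion of a second strand by coarse
graining follows the pattern of \cite{CI,CIV}.  The count of resampled
locations is a form of Kesten's pattern argument \cite{Ke}.  Extracting a
uniform component from the field is Nummelin's splitting \cite{Nu}.  The
effective coupling is, up to a constant factor, the surface tension of
\cite{AP}.  The covariance identity in Lemma~\ref{l.formulas} is of the kind
used in \cite{Ch08}.

We do not treat positive temperature.  There a large field no longer fixes a
spin exactly, and our cuts lose their independence.  The prefactor in
Theorem~\ref{t.boundary} also remains to be found.

\medskip\noindent{\bf Organisation.}
Section~\ref{s.overview} outlines the argument.  Section~\ref{s.tools}
introduces the cluster that contains an avalanche, and its cuts.
Section~\ref{s.gap} proves the central estimate.  Theorem~\ref{t.renewal} is
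derived in Section~\ref{s.renewal}, and the other two theorems in
Section~\ref{s.oz}.

\section{The resample in overview}\label{s.overview}

By \eqref{e.decay}, the spins at most sites are decided by the field nearby.
An avalanche is confined to a cluster of the remaining sites, and this cluster
has an exponential tail.  Suppose that the cluster passes some level through a
straight pipe with frozen walls.  The two sides then communicate through one
spin, and each side merely shifts the field at that spin.  If this field is
uniformly distributed, the shift is forgotten.  Such a site will be called a
cut.  Probabilities factorise exactly at cuts.

We must show that a long avalanche has cuts.  Its cluster has linear size, and
a second strand costs an extra exponential factor.  So the cluster has bounded
diameter at many levels.  At such a level we keep the two sides and resample
the field between them.  The chance that the two sides stay coupled can be
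arbitrarily small.  But it is always at most a constant times
$\kappa_-+\kappa_+$, where $\kappa_\pm$ is the strongest coupling that a side
offers to a single site.  A pipe joining the two best sites achieves this
order.  So a cut can be inserted at bounded relative cost.

The double pole has a simple source.  The spins at $0$ and $x$ are correlated
because the field at some site $y$ influences both.  The site $y$ can lie
anywhere along the chain of cuts from $0$ to $x$, and this accounts for the
extra factor $|x|$.

\section{Clusters, links and cuts}\label{s.tools}

This section sets up the objects just described.  We assume \eqref{e.decay}
throughout and fix $\ell$ with $|\ell|_1=1$.  By lattice symmetry we may take
$\ell_1=\max_i|\ell_i|\ge1/d$.  The \emph{height} of $v$ is
$\hgt v=\ell\cdot v$.  Distances and diameters are taken in the supremum norm,
for which height is $1$-Lipschitz.  We order $\Z^d$ by height, breaking ties
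lexicographically, and write $\prec$ for this order.

\subsection{Effective couplings}

Almost surely, all the minimisers considered below are unique.  The energy is
submodular:
$\mathcal H(\sigma\vee\sigma')+\mathcal H(\sigma\wedge\sigma')
\le\mathcal H(\sigma)+\mathcal H(\sigma')$.
Hence minimisers increase with the field and with the boundary condition.  A
site with $|h_v|>2d$ is \emph{frozen}: its spin is the sign of $h_v$.

Consider a finite system with a given boundary condition.  Write $y\to x$ if
the minimisers with $\sigma_y$ forced to be $+1$ and $-1$ differ at $x$.  For
disjoint sets $S$ and $T$, let $E(\sigma_S,\sigma_T)$ be the least energy
compatible with given spins on $S\cup T$.  Their \emph{effective coupling} is
\[
 K(S,T)\,=\,\tfrac14\bigl(E(+,-)+E(-,+)-E(+,+)-E(-,-)\bigr)\,,
\]
where $\pm$ denotes a constant configuration.  We call $E$ \emph{additive} if
it is a function of $\sigma_S$ plus a function of $\sigma_T$.

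\begin{lemma}\label{l.coupling}\leavevmode
\begin{enumerate}
\item $K(S,T)\ge0$, with equality if and only if $E$ is additive.
\item If $K(S,T)>0$, then $K(S',T')>0$ for disjoint $S'\supseteq S$ and
$T'\supseteq T$.
\item If $y\in S$, $x\in T$ and $y\to x$, then $K(S,T)>0$.
\item Let the system be a path with positive couplings on its edges.  Suppose
that, for every subpath avoiding the two endpoints, the total field on it is
smaller in absolute value than the sum of the couplings on the two edges that
leave it.  Then the endpoints have positive effective coupling.
\end{enumerate}
\end{lemma}

\pf{Proof: (1).}
Partial minimisation preserves submodularity.  So all mixed second differences
of $E$, in one spin of $S$ and one of $T$, have the same sign.  Each of them
appears in some telescoping sum for $4K(S,T)$.  Thus $K\ge0$, and $K=0$ exactly
when they all vanish.

\pf{(2,3).}
Additivity survives minimisation over $S'\setminus S$ and $T'\setminus T$.  If
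$E$ is additive, the optimal $\sigma_T$ does not depend on $\sigma_y$.

\pf{(4).}
By the hypothesis, when the endpoints agree, the constant configuration is the
unique minimiser.  Let $\sigma$ and $\sigma'$ be minimisers for the endpoint
values $(+,-)$ and $(-,+)$.  Then
\[
 \mathcal H(\sigma)+\mathcal H(\sigma')\,\ge\,
 \mathcal H(\sigma\vee\sigma')+\mathcal H(\sigma\wedge\sigma')\,\ge\,
 E(+,+)+E(-,-)\,.
\]
Equality on the right forces $\sigma'=-\sigma$.  Any edge across which $\sigma$
changes sign then makes the left inequality strict. \qed

\subsection{The open cluster}

Fix a large integer $R$, and put $B(v)=v+\Lambda_R$.  We give each site four
independent variables: the field $h_v$; a copy $h'_v$ of it; a \emph{flag},
present with probability $e^{-R}$; and a uniform variable $u_v\in[0,1]$.  The
\emph{hybrid field} $h^y$ equals $h'$ at sites $v\prec y$, and equals $h$
elsewhere.  It has the law of $h$.

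A site $v$ is \emph{settled} for a field $\fh$ if
$\sigma^{B(v),+}_v(\fh)=\sigma^{B(v),-}_v(\fh)$.  We denote the common value by
$s_v(\fh)$.  Every minimiser on a set containing $B(v)$ then takes this value
at $v$.  Define
\begin{align*}
 \cO&\,=\,\{v:v\text{ is flagged, or is unsettled for $h$ or for $h'$}\}\,,\\
 \cO^y&\,=\,\cO\cup B(y)\cup\{v:v\text{ is unsettled for }h^y\}\,.
\end{align*}
Sites in the set under consideration are \emph{open}, and the others are
\emph{closed}.  The status of $v$ depends only on the variables in $B(v)$.  The
two sets agree at heights differing from $\hgt y$ by more than $R$.  Let
$\cC(y)$ and $\cC^y$ be the connected components of $y$ in $\cO$ and in
$\cO^y$.

\begin{lemma}[Size bound]\label{l.size}
If $R$ is large, there are $C,c_0>0$ such that
$\PP(|\cC^y|\ge n)\le Ce^{-c_0n}$ for all $n$.  The same bound holds for
$\cC(y)\subseteq\cC^y$.
\end{lemma}

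\pf{Proof.}
Tile $\Z^d$ by cubes of side $R$.  A cube meets $\cO^y\setminus B(y)$ with
probability at most $R^d(e^{-R}+3m(R))$, which tends to zero.  These events
have a range of dependence, measured in cubes, that does not grow with $R$.
The Peierls argument applies. \qed

\smallskip
We fix such an $R$.  Each cluster is regarded as a finite system, with the
settled values as its boundary condition.  Its minimiser is the restriction of
the ground state.  The field is $h$ unless stated otherwise; on $\cC^y$ we may
also use $h^y$.

\begin{lemma}[Freezing]\label{l.freeze}
Let $v$ be settled for $h$.  Alter $h$ by freezing some settled sites at their
settled values, and alter it arbitrarily outside $B(v)$.  Then $v$ remains
settled, with the same value.
\end{lemma}

\pf{Proof.}
For the old field, $\sigma^{B(v),-}\le\sigma\le\sigma^{B(v),+}$ on $B(v)$.  We
have pinned some spins to their values in $\sigma$.  By monotonicity, this can
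only lower $\sigma^{B(v),+}$ and raise $\sigma^{B(v),-}$. \qed

\smallskip
Since $B(y)\subseteq\cC^y$, neither $\cC^y$ nor its boundary values depend on
$h_y$.  So for $\fh\in\{h,h^y\}$ there is a \emph{threshold}
$\theta_y(\fh)\in[-2d,2d]$, not depending on $h_y$, such that $\sigma_y(\fh)$
is the sign of $h_y-\theta_y(\fh)$.  If $y\to x$ in the system $\cC^y$, then
$\sigma_x=\sigma_y$ for all values of $h_y$.  Otherwise, and in particular if
$x\notin\cC^y$, the spin $\sigma_x$ does not depend on $h_y$.  Put
$\varphi(a,b)=4\,\PP(h_0<a\wedge b)\,\PP(h_0>a\vee b)\in(0,1]$.

\begin{lemma}[Correlations as avalanche probabilities]\label{l.formulas}
With the arrows taken in $\cC^0$ and in $\cC^y$ respectively,
\begin{align}
 \Gc(x)&\,=\,\E\bigl[\,2\rho(\theta_0(h))\,;\,0\to x\,\bigr]\,,\label{e.con}\\
 \Gd(x)&\,=\,\sum_{y\in\Z^d}\E\bigl[\,\varphi(\theta_y(h),\theta_y(h^y))\,;\,
 y\to0\text{ for }h,\ y\to x\text{ for }h^y\,\bigr]\,.\label{e.dis}
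\end{align}
\end{lemma}

\pf{Proof.}
For \eqref{e.con}, integrate over $h_0$ and use
$\Cov(h_0,\operatorname{sgn}(h_0-\theta))=2\varepsilon^2\rho(\theta)$.

Let $\check h^y$ be $h^y$ with $h_y$ replaced by $h'_y$, and let
$F_L=\sigma_x^{x+\Lambda_L,+}$.  Telescoping in the order $\prec$ gives
$F_L(h)-F_L(h')=\sum_y(F_L(h^y)-F_L(\check h^y))$.  Multiply by $\sigma_0(h)$
and take the mean.  For $y\ne x$, the term indexed by $y$ is at most
$2m(|x-y|_\infty-1)$ in absolute value.  By dominated convergence,
\[
 \Gd(x)\,=\,\sum_y\E\bigl[\sigma_0(h)\bigl(\sigma_x(h^y)-\sigma_x(\check h^y)\bigr)\bigr]\,.
\]
Each summand is the mean of the covariance of $\sigma_0(h)$ and $\sigma_x(h^y)$
over $h_y$ alone.  The signs of $h_y-a$ and $h_y-b$ have covariance
$\varphi(a,b)$, and \eqref{e.dis} follows. \qed

\subsection{Links}

A cluster $\cC$ \emph{links} an interval $I=[\alpha,\beta]$ if
\[
 K\bigl(\cC\cap\{\hgt\le\alpha\},\,\cC\cap\{\hgt\ge\beta\}\bigr)\,>\,0\,.
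\]
By convention, an interval that is empty or has length at most one is always
linked.  By Lemma~\ref{l.coupling}, a cluster that links $I$ links every
subinterval of $I$.  It links $I$ whenever $y\to x$ for two sites separated by
the interior of $I$.

If $\beta-\alpha>1$, the displayed coupling is a sum of non-negative terms, one
for each component $V$ of $\cC\cap\{\alpha<\hgt<\beta\}$.  Call $V$
\emph{linking} if its term is positive.  Whether a given set $V$ is a linking
component of the open sites in this slab depends only on the variables within
distance $R+1$ of $V$.

Define
\[
 p(n)\,=\,\sup_{\alpha\in\R}\PP\bigl(\cC(0)\text{ links }[\alpha,\alpha+n]\bigr)\,,
 \qquad \zeta\,=\,\liminf_{n\to\infty}\,-n^{-1}\log p(n)\,.
\]
Lemma~\ref{l.size} gives $\zeta>0$.  To see that $\zeta<\infty$, flag a segment
parallel to $e_1$, and make its neighbours unflagged with $h,h'>2d$.  Ask that
the partial sums of $h_v+2d-2$ along it stay in $[-1/2,1/2]$.  This has an
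exponential cost in the length, and Lemma~\ref{l.coupling}(4) applies.

\subsection{Cuts}

Let $\rho_0=\frac12\min\{\rho(a):|a+2d-2|\le2\}$.  A site $v$ is \emph{marked}
if $|h_v+2d-2|\le2$ and $u_v\rho(h_v)\le\rho_0$.  Given that $v$ is marked,
$h_v+2d-2$ is uniform on $[-2,2]$.  A site with $u_v>1/2$ is unmarked.  Set
$R_1=d(R+3)$ and $R_2=R_1+2R+2$.

\begin{definition}
The \emph{pipe} at $z$ is $\Pi_z=\{z+je_1:|j|\le R_1\}$.  Its \emph{wall}
consists of the sites $z+je_1\pm e_i$ with $|j|<R_1$ and $i\ge2$.  The site $z$
is a \emph{valve} if
\begin{itemize}
\item every wall site is unflagged and has $h,h'>2d$;
\item every pipe site is flagged, and $z$ is the only marked one; and
\item $h'_z>2d$.
\end{itemize}
A valve $z$ is a \emph{cut} of its cluster $\cC$ if
$\cC\cap\{v:|\hgt(v-z)|\le R+1\}\subseteq\Pi_z$.  For $\cO^y$, we consider only
cuts with $|\hgt(z-y)|>R_2$.
\end{definition}

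Removing a cut $z$ leaves two components: $\cC_z^+$, above height $\hgt z$, and
$\cC_z^-$, below it.  The \emph{upper data} are the set $\cC_z^+$, the fields
and valves in it, and the settled values on $\partial\cC^+_z\setminus\{z\}$.
The \emph{lower data} are defined likewise.  Minimising over $\cC_z^+$ with
$\sigma_z$ fixed leaves a constant minus $a\sigma_z$, where $|a|\le1$ and $a$
is a function of the upper data.  The spins in $\{z\}\cup\cC_z^-$ therefore
feel the upper side only through
\[
 w\,=\,h_z+2d-2+a\,.
\]

\begin{lemma}[Splitting at a cut]\label{l.split}
Condition on $z$ being a cut, for $\cO$ or for $\cO^y$.
\begin{enumerate}
\item The lower data, the upper data and $h_z$ are independent, and $h_z+2d-2$
is uniform on $[-2,2]$.  For $\cO^y$, the data on the side away from $y$ have
the same law as for $\cO$.
\item Other cuts differ from $z$ in height by more than $R+1$.  The cuts on
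either side are determined by the data on that side.
\item Let $v\in\cC_z^-$ and $x\in\{z\}\cup\cC_z^+$.  Then $v\to x$ if and only
if $v\to z$ and $z\to x$.  Moreover, $v\to z$ implies $|w|\le1$.
\item Let $F\ge0$ be a function of the lower data and $w$ that vanishes when
$|w|>1$.  Let $G\ge0$ be a function of the upper data.  Then $F$ and $G$ are
uncorrelated.
\end{enumerate}
The same statements hold with the two sides exchanged.
\end{lemma}

\pf{Proof: (1).}
Being a valve is an intersection of single-site events, so the sites are
independent given that $z$ is a valve.  Condition on this.  Then $z$ is a cut
exactly when two events occur.  The first is that the open component of $z+e_1$
in $\Z^d\setminus\{z\}$ lies in the upper half of the pipe together with
$\{\hgt>\hgt z+R+1\}$.  The second is its mirror image.

To verify that the first component equals such a set $V$, we need the status of
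the sites of $V\cup\partial V$ outside the pipe and the wall.  Since
$R_1\ell_1\ge R+3$, these have heights above $\hgt z+R$.  So the first event,
and on it the set $\cC_z^+$ and its boundary values, depend only on variables
at heights above $\hgt z$.

Let $z'\in\cC_z^+$ be a valve.  Its pipe is open and avoids the marked site
$z$, so it lies in $\cC_z^+$.  No site of its wall is lower than the bottom of
its pipe.  Thus the valves in $\cC_z^+$ are also determined at heights above
$\hgt z$.  The lower side is symmetric.  Finally, $\cO^y$ agrees with $\cO$ on
the pipe, on the wall, and on the side away from $y$.

\pf{(2).}
Another valve in the cluster is marked, so it is not in $\Pi_z$.  Its height
therefore differs from $\hgt z$ by more than $R+1$.  Whether it is a cut thus
involves only its own side of $z$.

\pf{(3).}
The minimiser on $\cC_z^+$ is a function of $\sigma_z$.  Only one edge joins
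$z$ to $\cC_z^-$, so $\sigma_z$ is the sign of $w$ when $|w|>1$.

\pf{(4).}
Given all the data, $w$ is uniform on $[a-2,a+2]$.  Its density on $[-1,1]$ is
$1/4$, whatever the value of $a$. \qed

\section{The resample and the mass gap}\label{s.gap}

Here is the central estimate.  Throughout this section, $\cC$ denotes either
$\cC(0)$ or $\cC^0$.

\begin{proposition}[Links without cuts are rare]\label{p.gap}
There are $C<\infty$ and $\delta\in(0,1)$ with the following property.  Let
$I_-\subset(-\infty,-R_2]$ and $I_+\subset[R_2,\infty)$ be compact intervals,
possibly empty, of total length $n$.  The probability that $\cC$ links both,
and has no cut with height in the interior of either, is at most
$Ce^{-(\zeta+\delta)n}$.
\end{proposition}

We reduce this to two lemmas, and prove them afterwards.  We may assume that
$n$ is large.  Let $\mathcal L$ be the event that $\cC$ links $I_-$ and $I_+$.
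By Lemma~\ref{l.size}, we can fix $C_1$ so that
\begin{equation}\label{e.size}
 \PP(|\cC|>C_1n)\,\le\,Ce^{-(\zeta+1)n}\,.
\end{equation}
Fix $M\ge20$ with $c_0M/10\ge\zeta+c_0$, and let $L$ be a large integer.
Inside the interiors of $I_\pm$, choose closed intervals $J_1,\dots,J_k$ of
length $L$, separated by gaps of at least $2R+4$, with $k=n/(L+2R+4)+O(1)$.  An
interval $J_i$ with midpoint $\mu$ is a \emph{neck} if
$\cC\cap\{|\hgt-\mu|\le L/6\}$ has diameter at most $ML$.

\begin{lemma}[Necks are common]\label{l.necks}
For all large $L$, the probability that $\mathcal L$ occurs, $|\cC|\le C_1n$,
and fewer than $k/2$ of the $J_i$ are necks is at most
$C_Le^{-(\zeta+c_0/16)n}$.
\end{lemma}

For disjoint $A,B\subseteq\{1,\dots,k\}$, let $\cE(A,B)$ be the event that
$\mathcal L$ occurs; that $A$ is exactly the set of $i$ for which some cut has
height in $J_i$; and that $J_i$ is a neck for each $i\in B$.

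\begin{lemma}[A neck can be resampled into a cut]\label{l.resample}
For all large $L$ there is $C_*<\infty$, not depending on $I_\pm$, $A$ or $B$,
such that for $i\in B$,
\[
 \PP\bigl(\cE(A,B)\bigr)\,\le\,C_*\,\PP\bigl(\cE(A\cup\{i\},B\setminus\{i\})\bigr)\,.
\]
\end{lemma}

\pf{Proof of Proposition~\ref{p.gap}.}
Fix $L$ so that both lemmas hold.  Iterating the second gives
$\PP(\cE(\emptyset,B))\le C_*^{|B|}\PP(\cE(B,\emptyset))$.  The events
$\cE(B,\emptyset)$ partition $\mathcal L$.  If $\mathsf n$ is the number of
necks, then
\[
 \E\bigl[(1+C_*^{-1})^{\mathsf n};\,\cE(\emptyset,\emptyset)\bigr]
 \,=\,\sum_BC_*^{-|B|}\,\PP\bigl(\cE(\emptyset,B)\bigr)\,\le\,\PP(\mathcal L)\,.
\]
On $\mathcal L\cap\{|\cC|\le C_1n\}$, each of $I_\pm$ that has length greater
than one has a linking component within distance $C_1n$ of the origin.  Such
events for $I_-$ and $I_+$ are independent.  With \eqref{e.size}, this gives,
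for every $\eta\in(0,1)$,
\[
 \PP(\mathcal L)\,\le\,Ce^{-(\zeta+1)n}+Cn^{2d}p(|I_-|)\,p(|I_+|)
 \,\le\,C_\eta e^{-(\zeta-\eta)n}\,.
\]
Hence
$\PP(\cE(\emptyset,\emptyset),\,\mathsf n\ge k/2)
\le C_\eta(1+C_*^{-1})^{-k/2}e^{-(\zeta-\eta)n}$.
Since $k$ is of order $n/L$, a small enough $\eta$ makes the rate here exceed
$\zeta$.  Lemma~\ref{l.necks} and \eqref{e.size} cover the remaining cases.
\qed

\subsection{Necks are common}

We pay for a second strand by independence, and use a coarse grid to keep the
entropy of its position small.

\pf{Proof of Lemma~\ref{l.necks}.}
Let $\Sigma_i$ be the slab of sites with height in the interior of $J_i$.  Tile
$\Z^d$ by cubes of side $L$.  For cubes $Q$ and $Q'$, consider the following
events.
\begin{itemize}
\item[$\mathsf A_i(Q)$:] a linking component of $\cO\cap\Sigma_i$ of diameter
at most $ML/10$ meets $Q$;
\item[$\mathsf B_i(Q)$:] a component of $\cO\cap\Sigma_i$ of diameter greater
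than $ML/10$ meets $Q$;
\item[$\mathsf D_i(Q')$:] a self-avoiding open path in $\Sigma_i$ with
$\lfloor L/4\rfloor$ steps starts in $Q'$.
\end{itemize}
Events with different indices $i$ depend on disjoint sets of variables.  Put
$\eta=c_0/32$.  For large $L$, the three probabilities are at most
\[
 L^de^{-(\zeta-\eta)L}\,,\qquad CL^de^{-(\zeta+c_0)L}\,,\qquad CL^de^{-c_0L/4}\,.
\]
Call $Q$ and $Q'$ \emph{distant} if their distance is at least $ML/2-2L$.  In
that case $\mathsf A_i(Q)$ and $\mathsf D_i(Q')$ are independent.

Suppose that the event in the lemma occurs.  For each $i$, the cluster contains
a linking component of $\cO\cap\Sigma_i$.  Choose a site $v_i$ in it, and let
$Q_i$ be the cube of $v_i$.  Then $\mathsf A_i(Q_i)\cup\mathsf B_i(Q_i)$
occurs.  This event has probability at most $CL^de^{-(\zeta-\eta)L}$.

If $J_i$ is not a neck, $\cC$ has a site in the middle third of the slab at
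distance greater than $ML/2$ from $v_i$.  Its cube $Q_i'$ is distant from
$Q_i$.  The event $\mathsf D_i(Q_i')$ occurs, because $\cC$ is connected and
leaves the slab.  So we have the event
$\mathsf B_i(Q_i)\cup(\mathsf A_i(Q_i)\cap\mathsf D_i(Q_i'))$.  Its probability
is at most $CL^{2d}e^{-(\zeta-\eta+c_0/4)L}$.

It remains to count the choices; the constants here do not depend on $L$.  The
set $X$ of cubes met by $\cC$ is connected, contains the cube of the origin,
and has at most $C(1+C_1n/L)\le C_2k$ elements.  So there are at most $e^{Ck}$
possibilities for $X$.  A cube meets at most two slabs.  If $n_i$ cubes of $X$
meet $\Sigma_i$, the cubes $Q_i$ and $Q_i'$ can therefore be chosen in at most
$\prod_in_i^2\le e^{4|X|}$ ways.  The set of necks can be chosen in at most
$2^k$ ways.  The probability in question is thus at most
\[
 (CL^{2d})^k\exp\bigl\{-(\zeta-\eta)Lk-c_0Lk/8\bigr\}\,.
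\]
As $c_0/8-\eta>c_0/16$, the lemma follows for large $L$. \qed

\subsection{Resampling a neck}

The new configuration will have the same cluster as the old one outside a band
of heights.  The flags are there to make this possible.

\pf{Proof of Lemma~\ref{l.resample}.}
Constants in this proof may depend on $L$ and $M$.  Let $\mu$ be the midpoint
of $J_i$, let $\lambda=L/12$, and let $[\alpha,\beta]$ be whichever of $I_\pm$
contains $J_i$.  Fix a possible value $Y$ of $\cC$ on $\cE(A,B)$.  Fix also
possible settled values $\mathsf s$, for both $h$ and $h'$, on $\partial Y$.
Let $\cE_{Y,\mathsf s}$ be the part of $\cE(A,B)$ on which these are realised.
Put
\begin{gather*}
 Y_-=Y\cap\{\hgt<\mu-\lambda\}\,,\qquad Z=Y\cap\{|\hgt-\mu|\le\lambda\}\,,\qquad
 Y_+=Y\cap\{\hgt>\mu+\lambda\}\,,\\
 S=Y\cap\{\hgt\le\alpha\}\,,\qquad T=Y\cap\{\hgt\ge\beta\}\,.
\end{gather*}
Let $Z_\pm$ be the set of sites of $Z$ adjacent to $Y_\pm$.  Let
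$N=\partial(Y_-\cup Y_+)\setminus Z$, a subset of $\partial Y$.  Since $J_i$ is
a neck, $Z$ has diameter at most $ML$.

\smallskip\noindent\emph{Step 1: the retained data.}
Fix $v_0\in Z$ and define
\[
 P\,=\,\{v\notin Y_-\cup Y_+:\ |\hgt v-\mu|\le\lambda+1,\
 |v-v_0|_\infty\le(M+d)L\}\,.
\]
Let $N_0$ consist of the sites of $N$ within distance $R$ of $P$.  Let $Y_0$
consist of the sites of $Y_-\cup Y_+$ within distance $R$ of $P\cup N_0$.  We
resample all variables on $P\cup N_0$, and the flags on $Y_0$.  These are
boundedly many variables, at heights within $L/6$ of $\mu$.  Let $\cG$ be
generated by all the other variables, and let
$\mathcal F=\{\PP(\cE_{Y,\mathsf s}\mid\cG)>0\}$.

Take the terms of the energy that involve $Y_-$, with boundary values
$\mathsf s$ on $N$.  Minimise them over $Y_-\setminus S$, giving all of $S$ a
common spin $\sigma_S$.  The result is a $\cG$-measurable function
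$E_-(\sigma_S,\sigma_{Z_-})$.  For $v\in Z_-$, and for given spins $\tau$ on
$Z_-\setminus\{v\}$, it has the form
\[
 \text{const}-\kappa\,\sigma_S\sigma_v-a\,\sigma_v-a'\sigma_S\,,\qquad\kappa\ge0\,.
\]
Here $\kappa+|a|$ is at most the number of edges from $v$ to $Y_-$.  Let
$\kappa_-$ be the largest such $\kappa$, attained by $v_-$ and $\tau_-$.
Define $E_+$, $\kappa_+$, $v_+$ and $\tau_+$ in the same way from $Y_+$ and
$T$.

\smallskip\noindent\emph{Step 2: the chance of a link before resampling.}
We claim that
\begin{equation}\label{e.before}
 \PP(\cE_{Y,\mathsf s})\,\le\,
 C\,\E\bigl[(\kappa_-+\kappa_+)\,;\,\mathcal F,\ \kappa_-\kappa_+>0\bigr]\,.
\end{equation}
On $\cE_{Y,\mathsf s}$ we have $K(S,T)>0$ in the fixed system $(Y,\mathsf s)$.
It suffices to bound the conditional probability of this inequality given
$\cG$.  The energy to be minimised over $\sigma_Z$ is
$E_-+E_0(\sigma_Z)+E_+$, where $E_0$ collects the remaining terms.  Changing
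the spins of $Z_-$ one at a time shows that
\[
 \bigl|E_-(\sigma_S,\sigma_{Z_-})-E_-(+,\sigma_{Z_-})-E_-(\sigma_S,+)+E_-(+,+)\bigr|
 \,\le\,4|Z|\kappa_-\,,
\]
and likewise for $E_+$.  If $\kappa_-$ or $\kappa_+$ vanishes, the
corresponding function is additive, and so $K(S,T)=0$.

In general, let $\Theta(\sigma_Z)$ be the total energy when
$\sigma_S=\sigma_T=+$.  Suppose that any two values of $\Theta$ differ by more
than $8|Z|(\kappa_-+\kappa_+)$.  Then the same $\sigma_Z$ is optimal for all
four values of $(\sigma_S,\sigma_T)$, and again $K(S,T)=0$.  Since
$Z\subseteq P$, the difference of two values of $\Theta$ is Gaussian given
$\cG$, with variance at least $4\varepsilon^2$.  A union bound over the
boundedly many pairs proves \eqref{e.before}.

\smallskip\noindent\emph{Step 3: the new geometry.}
Any two sites are joined by a lattice path that stays within distance two of
the straight segment between them; call such a path \emph{direct}.  Let $D$ be
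the line that descends from $v_+$ in direction $-e_1$, up to its first site of
height at most $\mu-\lambda/2$.

From each site of $Z_-$, ascend in direction $e_1$ until the height is at least
$\mu-\lambda/2$, and then take a direct path to the bottom of $D$.  From each
site of $Z_+$, descend until the height is at most $\mu+\lambda/2$, and then
take a direct path to the highest site of $D$ of height at most
$\mu+\lambda/2$.  Let $Z'$ be the union of $D$ and all these routes.  Let
$\Gamma$ be a shortest path from $v_-$ to $v_+$ in the union of $D$ and the
route from $v_-$.  It is an induced path.

The set $Z'$ is connected, lies in the band $\{|\hgt-\mu|\le\lambda\}$, and is
contained in $P$.  Its neighbours lie in $P\cup Y_-\cup Y_+$.  For $j\ge1$, no
neighbour of $v+je_1$ is lower than $v$, because $\ell_1=\max_i|\ell_i|$.  It
follows that the only sites of $Z'$ adjacent to $Y_\pm$ are those of $Z_\pm$.
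In particular, $Z'\cap N=\emptyset$, and $\Gamma$ meets $Z_-\cup Z_+$ only at
its endpoints.  At heights within $\lambda/2-5$ of $\mu$, both $Z'$ and
$\Gamma$ coincide with $D$.  Choose $z\in D$ with $|\hgt z-\mu|\le1$.

\smallskip\noindent\emph{Step 4: the new variables.}
On $\mathcal F\cap\{\kappa_-\kappa_+>0\}$, we ask the resampled variables to
satisfy the following conditions.
\begin{enumerate}
\item[(a)] The sites of $Z'\cup Y_0$ are flagged.  The other sites of
$P\cup N_0$ are not.
\item[(b)] The sites of $N_0$ are frozen, for $h$ and for $h'$, at the values
given by $\mathsf s$.
\item[(c)] On $P\setminus N_0$, $h'>2d$.  On $P\setminus(N_0\cup\Gamma)$, the
field $h$ is frozen: at $\tau_\pm$ on $Z_\pm\setminus\{v_\pm\}$, and at $+1$
elsewhere.
\end{enumerate}
To state the last condition, fix the frozen spins and minimise over $Y_\pm$.
What remains is a path from $\sigma_S$ through $\Gamma$ to $\sigma_T$, with
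couplings $\kappa_-,1,\dots,1,\kappa_+$.  The net field $\tilde h_v$ at
$v\in\Gamma$ is $h_v$ plus a $\cG$-measurable shift of size at most $2d$.  At
$z$ the shift is $2d-2$.
\begin{enumerate}
\item[(d)] For $v\in\Gamma\setminus\{z\}$, $u_v>1/2$ and
$|\tilde h_v|\le1/(4|\Gamma|)$.  The site $z$ is marked, and
\[
 \Bigl|\sum_{v\in\Gamma}\tilde h_v\Bigr|\,<\,\min\{\kappa_-+\kappa_+,\,1/4\}\,.
\]
\end{enumerate}
The last inequality confines $\tilde h_z$ to a subinterval of $[-1/2,1/2]$ of
length $2\min\{\kappa_-+\kappa_+,1/4\}$, and $\kappa_\pm\le2d$.  The other
requirements have probability bounded below.  So (a)--(d) hold with conditional
probability at least $c(\kappa_-+\kappa_+)$.  Let $\cE'_{Y,\mathsf s}$ be the
event that $\mathcal F$ occurs, $\kappa_-\kappa_+>0$, and (a)--(d) hold.  By
\eqref{e.before},
\begin{equation}\label{e.after}
 \PP(\cE_{Y,\mathsf s})\,\le\,C\,\PP(\cE'_{Y,\mathsf s})\,.
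\end{equation}

\smallskip\noindent\emph{Step 5: the outcome.}
Almost every configuration in $\cE'_{Y,\mathsf s}$ agrees, outside the
resampled variables, with a configuration in $\cE_{Y,\mathsf s}$.  We compare
the two.

A site $v\in Y_-\cup Y_+$ is still open: either it lies in $Y_0$ and is
flagged, or its own flag and the fields in $B(v)$ are unchanged.  A site of $N$
is still closed, with the same settled values.  For $N_0$ this holds by (a) and
(b).  For $v\in N\setminus N_0$ it follows from Lemma~\ref{l.freeze}, applied
to $h$ and to $h'$, because $B(v)$ avoids $P$.  (The sites at which $\cO^0$ and
$\cO$ may differ are too far away to be affected.)  The sites of $Z'$ are open,
and those of $P\setminus Z'$ are closed.  Every component of $Y_\pm$ is
adjacent to $Z_\pm$.  The new cluster is therefore exactly
$Y_-\cup Z'\cup Y_+$.

For large $L$, the site $z$ is a cut of this cluster.  Cuts and necks in the
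other intervals $J_j$ are unchanged, and so is the link across the other one of
$I_\pm$.  By (d), the total field on any subpath of $\Gamma$ has size at most
$3/4$, and on all of $\Gamma$ it has size less than $\kappa_-+\kappa_+$.  A
proper subpath is left by an edge of coupling one.  So $K(S,T)>0$ by
Lemma~\ref{l.coupling}(4).  We have shown that
$\cE'_{Y,\mathsf s}\subseteq\cE(A\cup\{i\},B\setminus\{i\})$ up to a null set.

Finally, a configuration in $\cE'_{Y,\mathsf s}$ determines $Y_\pm$, as the
parts of its cluster outside the band.  The set $Z$ lies within distance $ML$
of any site of $Y_-$ of height at least $\mu-L/6$, and such sites exist.  So
there are boundedly many possibilities for $Z$.  Given $Z$, the configuration
determines $\mathsf s$ on $N$, and the rest of $\partial Y$ has bounded size.
Hence the events $\cE'_{Y,\mathsf s}$ have bounded overlap.  Summing
\eqref{e.after} over $(Y,\mathsf s)$ completes the proof. \qed

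\section{The renewal representation}\label{s.renewal}

We now prove Theorem~\ref{t.renewal}.  We first construct the step law and show
that it has mass one.  We then decompose the two correlation functions at cuts.

Call $k:\Z^d\to[0,\infty)$ \emph{short} if $k(x)\le Ce^{-\zeta\hgt x-c|x|}$ for
some $C,c>0$.  Sums and convolutions of short functions are short.  By taking a
weighted geometric mean of the two bounds, we see that $k$ is short if
\begin{equation}\label{e.short}
 k(x)\,\le\,C\min\bigl\{e^{-(\zeta+\delta)\hgt x},\,e^{-c|x|}\bigr\}\,.
\end{equation}

\subsection{The step law}

Let $\PP^\circ$ be $\PP$ conditioned on $0$ being a cut for $\cO$, an event of
positive probability.  For cuts $z$ and $z'$ with $z$ below $z'$, write
$K(z,z')$ for the effective coupling of $\{z\}\cup\cC_z^-$ and
$\{z'\}\cup\cC_{z'}^+$.  Define
\begin{align*}
 g(x)&\,=\,\PP^\circ\bigl(x\in\cC_0^+\text{ is a cut},\ 0\to x\bigr)\,,\\
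 q(x)&\,=\,\PP^\circ\bigl(x\in\cC_0^+\text{ is a cut},\ K(0,x)>0\bigr)\,,\\
 \Phi(x)&\,=\,\PP^\circ\bigl(x\in\{0\}\cup\cC_0^+,\ 0\to x\bigr)\,.
\end{align*}
Define $f$ and $q_0$ as $g$ and $q$, with the further requirement that $x$ be
the lowest cut in $\cC_0^+$.  Define $\psi$ as $\Phi$, with the further
requirement that no cut have height in $(0,\hgt x]$.  Note that $\psi(0)=1$.
Proposition~\ref{p.gap} with $I_+=[R_2,\hgt x]$, and Lemma~\ref{l.size}, give
\eqref{e.short} for $f$, $q_0$ and $\psi$.  So these three functions are short.

\begin{lemma}[Renewal equations]\label{l.equations}
With $U=\sum_{j\ge0}f^{*j}$,
\[
 g\,=\,f*U\,,\qquad\Phi\,=\,U*\psi\,,\qquad q\,\le\,U*(q_0+q_0*g)\,.
\]
\end{lemma}

\pf{Proof.}
Splitting at the lowest cut $z\in\cC_0^+$ by Lemma~\ref{l.split} gives
$g=f+f*g$ and $\Phi=\psi+f*\Phi$.  Since $f$ is carried by heights above one,
iteration terminates and yields the first two claims.

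For a cut $z\in\cC_0^+$, minimise over the sites between $0$ and $z$.  This
leaves the terms $-K(0,z)\sigma_0\sigma_z-a'\sigma_z$ involving $\sigma_z$,
with $K(0,z)+|a'|\le1$.  Thus $0\to z$ exactly when $|w+a'|<K(0,z)$.  Given the
data on both sides of $z$, this has probability $K(0,z)/2$.  Hence $f$ and $g$
are unchanged if we replace the indicator of $0\to x$ by $K(0,x)/2$.

Now let $z$ be the lowest cut in $\cC^+_0$ and let $x$ be a higher one.  Put
$K_1=K(0,z)$ and $K_2=K(z,x)$.  For $K(0,x)$ to be positive, both $K_1$ and
$K_2$ must be positive.  Moreover, the net field at $z$ must have size at most
$K_1+K_2$, since otherwise $\sigma_z$ does not depend on $\sigma_0$ or
$\sigma_x$.  Given the data on both sides of $z$, this has probability at most
\[
 \tfrac12K_1\one_{\{K_2>0\}}+\tfrac12K_2\one_{\{K_1>0\}}\,.
\]
The two sides are independent, so $q\le q_0+f*q+q_0*g$.  Iteration gives the
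third claim. \qed

\begin{proposition}[Normalisation]\label{p.normal}
$\widehat f(\zeta\ell)=1$.
\end{proposition}

\pf{Proof.}
At most one cut has height in $[n,n+1)$.  So the sum of $g(x)$ over such
heights is at most $Cp(n)$, and $\widehat g(r\ell)<\infty$ for $0\le r<\zeta$.
Since $\widehat g=\sum_{j\ge1}\widehat f^{\,j}$, we have $\widehat f(r\ell)<1$
for these $r$.  Thus $\widehat f(\zeta\ell)\le1$.

Suppose that $\widehat f(\zeta\ell)<1$.  As $f$ and $q_0$ are short, there is
$r\in(\zeta,\zeta+\delta)$ with $\widehat f(r\ell)<1$ and
$\widehat q_0(r\ell)<\infty$.  Lemma~\ref{l.equations} gives
$\widehat q(r\ell)<\infty$, so that $q(x)\le Ce^{-r\hgt x}$.

Let $\cC(0)$ link $[\alpha,\alpha+n]$.  By \eqref{e.size} and
Proposition~\ref{p.gap}, at a cost of $Ce^{-rn}$ in probability we may assume
that $|\cC(0)|\le C_1n$ and that some cut has height in $(\alpha,\alpha+n)$.
Let $z$ and $z'$ be the lowest and highest such cuts.  The cluster links
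$[\alpha,\hgt z]$ and $[\hgt z',\alpha+n]$, with no cut in the interior of
either.  Also $K(z,z')>0$ if $z\ne z'$.  We split at $z$ and $z'$, and apply
Proposition~\ref{p.gap} with the origin moved to each of them.  For given $z$
and $z'$, the probability is at most
\[
 Ce^{-(\zeta+\delta)(\hgt z-\alpha)}\,e^{-r\hgt(z'-z)}\,
 e^{-(\zeta+\delta)(\alpha+n-\hgt z')}\,\le\,Ce^{-rn}\,.
\]
Hence $p(n)\le Cn^{2d}e^{-rn}$.  This contradicts the definition of $\zeta$.
\qed

\subsection{The two correlation functions}

It remains to attach the pieces that contain the sources of the avalanches.

\pf{Proof of Theorem~\ref{t.renewal}.}
\emph{The connected function.}
In \eqref{e.con}, let $z$ be the lowest cut of $\cC^0$ with height in
$(R_2,\hgt x]$.  Let $a_0(x)$ be the contribution from configurations with no
such cut.  When $z$ exists, $\theta_0(h)$ and the event $0\to z$ are determined
by the lower data at $z$ and by $w$.  Lemma~\ref{l.split} gives
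$\Gc=a_0+a'*\Phi$, where
\[
 a'(z)\,=\,\E\bigl[\,2\rho(\theta_0(h))\,;\ z\text{ is the lowest cut above
 height }R_2,\ 0\to z\,\bigr]\,.
\]
Both $a_0$ and $a'$ satisfy \eqref{e.short}, by Proposition~\ref{p.gap} and
Lemma~\ref{l.size}.  We set $a_1=a'*\psi$.

\smallskip\noindent\emph{The disconnected function.}
Consider the term indexed by $y$ in \eqref{e.dis}.  Among the cuts of $\cC^y$,
let
\begin{itemize}
\item $z_+$ be the lowest with height in
$(\max\{\hgt y,0\}+R_2,\ \hgt x]$; and
\item $z_-$ be the highest with height in
$[0,\ \min\{\hgt y,\hgt x\}-R_2)$.
\end{itemize}
Either may fail to exist.  If $z_+$ exists, the minimum above is $\hgt y$.  If
$z_-$ exists, the maximum is $\hgt y$.

Suppose that $z_+$ exists.  The fields $h$ and $h^y$, and their settled values,
agree at $z_+$ and on its upper side.  So the two systems share one value of
$w$.  Both thresholds, the event $y\to0$ for $h$, and the event $y\to z_+$ for
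$h^y$ are determined by $w$ and the lower data.  By Lemma~\ref{l.split}, we may
replace the target $x$ by $z_+$ and extract the factor $\Phi(x-z_+)$.

Suppose that $z_-$ exists.  Since $h^y_{z_-}=h'_{z_-}>2d$, this site is frozen
for $h^y$.  So $\theta_y(h^y)$ and the avalanche from $y$ for $h^y$ above $z_-$
depend only on the upper data at $z_-$.  We apply Lemma~\ref{l.split} for $h$,
with the sides exchanged.  The definitions of $\cO$ and of cuts are invariant
under $v\mapsto-v$.  So we may replace the target $0$ by $z_-$ and extract the
factor $\Phi(z_-)$.

After each extraction, the remaining conditions no longer involve the old
target.  Summing over $y$ and $z_\pm$, and using translation invariance, we
obtain
\[
 \Gd\,=\,b_0+b_+*\Phi+\Phi*b_-+\Phi*b'*\Phi\,.
\]
The four terms correspond to the existence of neither cut, of $z_+$ only, of
$z_-$ only, and of both.

Each $k\in\{b_0,b_+,b_-,b'\}$ has the form $k(x)=\sum_yk_y(x)$, where $k_y(x)$
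is bounded as follows.  Let $\hgt x\ge0$, and let $\gamma$ be the point of
$[0,\hgt x]$ nearest to $\hgt y$.  Set
\[
 I_-=[R_2,\gamma-R_2]\,,\qquad I_+=[\gamma+R_2,\hgt x-R_2]\,.
\]
Then $k_y(x)$ is at most the probability that $y\to0$ for $h$, that $y\to x$
for $h^y$, and that $\cC^y$ has no cut with height in the interior of $I_-$ or
$I_+$.

The first arrow implies that $\cC^y$ links $I_-$.  The second implies that it
links $I_+$ for the field $h^y$.  This is the same as linking $I_+$ for $h$,
because the two fields agree within distance $R+1$ of that slab.  When
non-empty, $I_-$ lies at least $R_2$ below $\hgt y$, and $I_+$ lies at least
$R_2$ above it.  Proposition~\ref{p.gap}, with the origin moved to $y$, and
Lemma~\ref{l.size} now give
\[
 k_y(x)\,\le\,C\min\bigl\{e^{-(\zeta+\delta)\hgt x},\,e^{-c(|x|+|y|)}\bigr\}\,.
\]
This holds also when $\hgt x<0$, where only the second bound has content.
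Taking the geometric mean as before and summing over $y$, we find that $k$ is
short.  We set $b_1=(b_++b_-)*\psi$ and $b_2=b'*\psi*\psi$.  With
Lemma~\ref{l.equations}, this proves (1) and~(3).

\smallskip\noindent\emph{Positivity.}
Take a flagged induced path whose neighbours are unflagged and have $h,h'>2d$.
If the absolute values of the net fields on the path sum to less than one,
forcing any of its spins aligns them all.  We may also ask that $h'>2d$ along
the path, and prescribe which of its sites are marked.  All this has positive
probability.

When $\hgt x$ is large, choose a path that rises in direction $e_1$ from
$-R_1e_1$ to about height $\hgt x/2$, crosses over, and rises to $x+R_1e_1$.
Mark only $0$ and $x$.  This shows that $f(x)>0$.

Next take a long segment of the first axis, centred at $y=0$.  Treat the other
sites of $B(0)\cup\partial B(0)$ in the same way as its neighbours, and mark
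only the sites $\pm je_1$, for a large $j$.  This shows that $a'(je_1)>0$ and
$b'(2je_1)>0$.  Since $\psi(0)=1$, neither $a_1$ nor $b_2$ vanishes.  Together
with Proposition~\ref{p.normal}, this proves~(2). \qed

\section{Ornstein--Zernike consequences}\label{s.oz}

We use the following form of the multivariate local renewal theorem.  For
related statements, see \cite[Section~4]{CI}.

\begin{proposition}[{\cite[Theorem~15.11]{FH}}]\label{p.local}
Let $\nu$ be a probability law on $\Z^d$, carried by an open half-space whose
boundary contains the origin.  Suppose that $\nu$ has an exponential moment and
a positive-definite covariance, and that its support generates $\Z^d$.  There
is a neighbourhood in $S^{d-1}$ of the direction of the mean of $\nu$ on which
the following holds.  For each $n$ there is a unique $s(n)$ near $0$ such that
$e^{s(n)\cdot x}\nu(x)$ is a probability law whose mean has direction $n$.  The
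map $s$ is real-analytic.  For a positive real-analytic function $\Psi$,
\[
 \sum_{j\ge1}\nu^{*j}(x)\,=\,\Psi(\hat x)\,|x|^{-(d-1)/2}\,
 e^{-s(\hat x)\cdot x}\,(1+o(1))
\]
as $|x|\to\infty$, locally uniformly in $\hat x$.
\end{proposition}

\pf{Proof of Theorem~\ref{t.oz}.}
\emph{The convex body.}
The domain on which $\widehat G_{\rm con}$ is finite is convex, and it is invariant
under lattice symmetries.  By \eqref{e.con} and Lemma~\ref{l.size}, it contains
a neighbourhood of the origin.  By Theorem~\ref{t.renewal}, near
$\zeta(\ell)\ell$ it coincides with $\{\widehat f<1\}$.  There
$\ell\cdot\nabla\widehat f>0$.  The Hessian of $\log\widehat f$ is a covariance
matrix, and it is positive definite because $f$ charges all sites of large
height.

So each ray from the origin leaves $\cW$ at a point $\zeta(\ell)\ell$, near
which $\partial\cW$ is analytic and positively curved.  Hence $\cW$ is a
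compact convex body whose Gauss map is an analytic diffeomorphism.  Its support
function $\xi$ is therefore an analytic norm with a strictly convex unit ball.
If $t(n)\in\partial\cW$ has outer normal $n$, then $\xi(x)=t(\hat x)\cdot x$
and $\nabla\xi(x)=t(\hat x)$.

\smallskip\noindent\emph{Asymptotics near one direction.}
Fix $n_0\in S^{d-1}$, and choose $\ell$ with $t(n_0)=\zeta(\ell)\ell$.  The law
$\nu(x)=e^{t(n_0)\cdot x}f(x)$ satisfies the hypotheses of
Proposition~\ref{p.local}, and its mean has direction $n_0$.  For $n$ near
$n_0$ we have $s(n)=t(n)-t(n_0)$.  Thus, for $\hat x$ near $n_0$,
\begin{equation}\label{e.U}
 U(x)\,=\,\Psi(\hat x)\,|x|^{-(d-1)/2}\,e^{-\xi(x)}\,(1+o(1))\,.
\end{equation}

Let $v(n)=\nabla\widehat f(t(n))$.  This is the mean of the law
$\nu_n(x)=e^{t(n)\cdot x}f(x)$, and it points in direction $n$.  We have
$U*U=\sum_{j\ge0}(j+1)f^{*j}$.  Fix $\eta>0$.  If $j$ differs from
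$|x|/|v(\hat x)|$ by more than $\eta|x|$, then $|x-jv(\hat x)|\ge c(j+|x|)$.
Chernoff's bound then gives $\nu_{\hat x}^{*j}(x)\le Ce^{-c'(j+|x|)}$.  By
\eqref{e.U}, such terms are negligible, and so
\begin{equation}\label{e.UU}
 (U*U)(x)\,=\,\frac{|x|}{|v(\hat x)|}\,U(x)\,(1+o(1))\,.
\end{equation}

Let $k$ be short and not identically zero, and let $W$ be $U$ or $U*U$.  We
claim that
\begin{equation}\label{e.conv}
 (k*W)(x)\,=\,\widehat k(t(\hat x))\,W(x)\,(1+o(1))\,.
\end{equation}
For $n$ near $n_0$, $e^{t(n)\cdot y}k(y)\le Ce^{-c|y|}$.  A walk with step law
$\nu_n$ gains height at least one at each step, so
$e^{t(n)\cdot z}W(z)\le1+|z|$ for every $z$.  Hence the terms $k(y)W(x-y)$ with
$|y|>C'\log|x|$ are negligible when $C'$ is large.  For the other terms,
$\xi(x-y)=\xi(x)-t(\hat x)\cdot y+o(1)$.  By \eqref{e.U} and \eqref{e.UU},
$W(x-y)=e^{t(\hat x)\cdot y}W(x)(1+o(1))$, uniformly in these $y$.  This proves
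\eqref{e.conv}.

Now use Theorem~\ref{t.renewal}(3).  The terms $a_0$ and $b_0$ are
exponentially smaller than $U$, and $b_1*U$ is $O(U)$.  We obtain both
asymptotics for $\hat x$ near $n_0$, with
\[
 A_{\rm con}(n)\,=\,\widehat a_1(t(n))\,\Psi(n)\,,\qquad
 A_{\rm dis}(n)\,=\,\widehat b_2(t(n))\,\Psi(n)/|v(n)|\,.
\]
These functions are positive and real-analytic.  Finitely many such
neighbourhoods cover the sphere.  The amplitudes agree on overlaps, since they
describe the same correlation functions. \qed

\pf{Proof of Theorem~\ref{t.boundary}.}
Write $\zeta_1=\zeta(e_1)$.  By the symmetry and convexity of $\cW$, we have
$\xi(e_1)=\zeta_1$ and $\xi(y)\ge\zeta_1|y|_\infty$.  Let $\pi(y)$ be the
probability that $\sigma_0$ depends on $h_y$.  By \eqref{e.con}, $\pi(y)$ is
within constant factors of $\Gc(y)$.  If $y\notin\Lambda_L$, then
$m(L)\ge\pi(y)$.  Taking $y=(L+1)e_1$ and applying Theorem~\ref{t.oz} gives the
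lower bound.

For the upper bound, suppose that
$\sigma_0^{\Lambda_L,+}\ne\sigma_0^{\Lambda_L,-}$.  For large $L$, the origin
is then open.  By Lemma~\ref{l.size}, at a cost of $Ce^{-(\zeta_1+1)L}$ we may
assume that $|\cC(0)|\le C'L$.  There is then an integer
$r\in[L-R-L^{1/2}-1,\,L-R]$ such that
$T=\cC(0)\cap(\Lambda_r\setminus\Lambda_{r-1})$ has at most $C'L^{1/2}$ sites.

Put $V=\cC(0)\cap\Lambda_{r-1}$.  On $\partial V\setminus T$, both
$\sigma^{\Lambda_L,\pm}$ take the settled values.  Pass from one of these
configurations to the other by changing the spins of $T$ one at a time.  We
find $y\in T$, and spins on $T\setminus\{y\}$, for which the minimiser on $V$
at the origin depends on $\sigma_y$.

Freeze $T\setminus\{y\}$ at these spins.  Freeze also the sites of
$\partial V\setminus T$ within distance $R$ of $T$, at their settled values.
By Lemma~\ref{l.freeze}, the rest of $\partial V$ keeps its settled values,
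whatever the value of $h_y$.  So, for the altered field, $\sigma_0$ depends on
$h_y$.

There are $\exp\{O(L^{1/2}\log L)\}$ choices of $y$, the frozen set and its
signs.  For each choice, the event that freezing has the stated effect is
independent of the field on the frozen set.  Its probability is thus at most
$e^{O(L^{1/2})}\pi(y)$.  Since $\pi(y)\le Ce^{-\zeta_1r}$, the upper bound
follows. \qed

\begin{thebibliography}{99}

\bibitem{AHP} M. Aizenman, M. Harel and R. Peled,
Exponential decay of correlations in the 2D random field Ising model,
\emph{J. Stat. Phys.} 180 (2020), 304--331.

\bibitem{AP} M. Aizenman and R. Peled,
A power-law upper bound on the correlations in the 2D random field Ising model,
\emph{Comm. Math. Phys.} 372 (2019), 865--892.

\bibitem{AW} M. Aizenman and J. Wehr,
Rounding effects of quenched randomness on first-order phase transitions,
\emph{Comm. Math. Phys.} 130 (1990), 489--528.

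\bibitem{ALPRR} M. C. Angelini, C. Lucibello, G. Parisi, F. Ricci-Tersenghi and
T. Rizzo, New loop expansion for the random magnetic field Ising ferromagnets
at zero temperature, arXiv:1906.04437.

\bibitem{AK} Y. Aoun and K. Khettabi,
Non-perturbative finite connectivities in supercritical Bernoulli percolation
on $\Z^d$ with $d\ge3$, arXiv:2610.08682.

\bibitem{BN} Y. Bar-Nir,
Upper and lower bounds for the correlation length of the two-dimensional
random-field Ising model, arXiv:2205.01522.

\bibitem{CI} M. Campanino and D. Ioffe,
Ornstein--Zernike theory for the Bernoulli bond percolation on $\Z^d$,
\emph{Ann. Probab.} 30 (2002), 652--682.

\bibitem{CIV} M. Campanino, D. Ioffe and Y. Velenik,
Ornstein--Zernike theory for finite range Ising models above $T_c$,
\emph{Probab. Theory Related Fields} 125 (2003), 305--349.

\bibitem{Ch08} S. Chatterjee,
A new method of normal approximation,
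\emph{Ann. Probab.} 36 (2008), 1584--1610.

\bibitem{Ch18} S. Chatterjee,
On the decay of correlations in the random field Ising model,
\emph{Comm. Math. Phys.} 362 (2018), 253--267.

\bibitem{DW} J. Ding and M. Wirth,
Correlation length of the two-dimensional random field Ising model via greedy
lattice animal, arXiv:2011.08768.

\bibitem{DX} J. Ding and J. Xia,
Exponential decay of correlations in the two-dimensional random field Ising
model, \emph{Invent. Math.} 224 (2021), 999--1045.

\bibitem{FH} A. Fribergh and A. Hammond,
Mass gap for finite connections in supercritical percolation,
arXiv:2611.31981.

\bibitem{IM} Y. Imry and S.-K. Ma,
Random-field instability of the ordered state of continuous symmetry,
\emph{Phys. Rev. Lett.} 35 (1975), 1399--1401.

\bibitem{Ke} H. Kesten,
On the number of self-avoiding walks,
\emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem{LMR} C. Lucibello, F. Morone and T. Rizzo,
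One-dimensional disordered Ising models by replica and cavity methods,
arXiv:1401.5052.

\bibitem{MPR} F. Morone, G. Parisi and F. Ricci-Tersenghi,
Large deviations of correlation functions in random magnets,
arXiv:1308.2037.

\bibitem{Nu} E. Nummelin,
A splitting technique for Harris recurrent Markov chains,
\emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 309--318.

\bibitem{OZ} L. S. Ornstein and F. Zernike,
Accidental deviations of density and opalescence at the critical point of a
single substance, \emph{Proc. Akad. Sci. Amsterdam} 17 (1914), 793--806.

\bibitem{PS} G. Parisi and N. Sourlas,
Random magnetic fields, supersymmetry, and negative dimensions,
\emph{Phys. Rev. Lett.} 43 (1979), 744--745.

\bibitem{Y} H. Yoshizawa, R. A. Cowley, G. Shirane, R. J. Birgeneau,
H. J. Guggenheim and H. Ikeda,
Random-field effects in two- and three-dimensional Ising antiferromagnets,
\emph{Phys. Rev. Lett.} 48 (1982), 438--441.

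\end{thebibliography}

\end{document}
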